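\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{Rem}{Remark}[section]

\def\R{{\bf R}}
\def\LL{\mathcal{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\begin{frontmatter}

\title{H\"older continuity of the time derivative for $u_t=\Delta_p u$ and a Liouville-type theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first show that every weak solution of the evolutionary $p$-Laplace equation
$$u_t=\dv\big(|\nabla u|^{p-2}\nabla u\big),\qquad p>2,$$
has a locally H\"older continuous time derivative, in every dimension. Weak solutions are therefore of class $C^{1,\alpha}$ in space and time jointly. Previously $u_t$ was known to be locally bounded. The proof combines the recent solution of the elliptic $C^{p'}$ conjecture with a Poincar\'e inequality for the weight $|\nabla u|^{p-2}$, which holds between nonzero levels of $u_t$. We then give two applications. Ancient solutions of at most slightly supercritical growth have the form $ct+v(x)$, and $u_t$ obeys the strong maximum principle at every level except zero.
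\end{abstract}

\begin{keyword}
Evolutionary $p$-Laplace equation \sep time derivative \sep H\"older estimate \sep Liouville-type theorem \sep strong maximum principle

\MSC[2020] 35K92 \sep 35B65 \sep 35B53
\end{keyword}

\end{frontmatter}

\section{Introduction}

Our aim is to prove an interior H\"older estimate for the time derivative of weak solutions of the evolutionary $p$-Laplace equation
\begin{equation}\label{E}
u_t=\Delta_pu:=\dv\big(|\nabla u|^{p-2}\nabla u\big),\qquad p>2,
\end{equation}
in any dimension $n\geq1$. This is the model equation for diffusion that degenerates with the gradient. It describes non-Newtonian filtration and, for large $p$, growing sandpiles. Disturbances travel with finite speed, so a solution may be constant in one open set and not in another. The standard reference is the monograph \cite{D2}. Below, $Q_r=B_r\times(-r^2,0]$ and $p'=p/(p-1)$.

The spatial gradient has been known to be continuous since the 1980s.

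\medskip
{\bf Theorem A (DiBenedetto and Friedman \cite{DF}; see also \cite{D2}).} {\it Let $u$ be a weak solution of (\ref{E}) in $Q_1$ with $|u|\leq M$, and let $0<s<1$. Then $\nabla u$ is bounded and H\"older continuous in $Q_s$. The exponent depends only on $n,p$, and the norm only on $n,p,M,s$.}
\medskip

Much less is known about $u_t$, which by definition is only a distribution. Lindqvist \cite{L} showed that it is a function, and $L^2$ estimates can be found in \cite{CM,FPS}. Boundedness was obtained only recently, by the Bernstein method.

\medskip
{\bf Theorem B (Lee, Lian, Yun and Zhang \cite{LLYZ}).} {\it Let $u$ be a weak solution of (\ref{E}) in $Q_1$ with $|u|\leq M$. Then $|u_t|\leq C(n,p,M)$ almost everywhere in $Q_{1/2}$.}
\medskip

Lipschitz estimates in time for related equations are proved in \cite{LY,P2}. By Theorem B, each time slice of $u$ solves a $p$-Poisson equation with bounded right-hand side. The $C^{p'}$ conjecture states that solutions of such equations are of class $C^{1,1/(p-1)}$. It has just been settled, through the following estimate for $p$-harmonic functions.

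\medskip
{\bf Theorem C (Lee and Oh \cite{LO}).} {\it Let $p>2$. There are $\alpha_0>1/(p-1)$ and $C_0$, depending only on $n$ and $p$, such that every bounded weak solution of $\Delta_ph=0$ in $B_1\subset\R^n$ satisfies}
$$|\nabla h(x)-\nabla h(0)|\leq C_0|x|^{\alpha_0}\sup_{B_1}|h|,\qquad x\in B_{1/2}.$$

This is trivial for $n=1$. For $n=2$ it goes back to Baernstein and Kovalev \cite{BK}, and Ara\'ujo, Teixeira and Urbano \cite{ATU} used it to prove the planar conjecture. The proof in \cite{LO} is computer-assisted. A proof without computer verification for $n=3,4$ is given in \cite{P1}.

Theorems B and C together determine the optimal regularity of $u$ in space (cf.\ \cite{LLYZ,P2}). They do not decide whether $u_t$ is continuous, that is, whether a weak solution of (\ref{E}) is a $C^1$ function. To our knowledge this has been open even for $n=2$. The difficulty is that $u_t$ solves a linear equation with diffusivity comparable to $|\nabla u|^{p-2}$, and this weight can vanish on open sets. Our main result answers the question.

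\begin{Th}\label{T1} {\bf (H\"older estimate).}
Let $n\geq1$ and $p>2$. There is $\alpha=\alpha(n,p)\in(0,1)$ with the following property. If $u$ is a weak solution of (\ref{E}) in $Q_1$ and $|u|\leq M$, then $u_t$ exists everywhere in $Q_{1/2}$, and
\begin{equation}\label{main}
|u_t(x,t)-u_t(y,s)|\leq C(n,p,M)\big(|x-y|+|t-s|^{1/2}\big)^{\alpha}
\end{equation}
for all $(x,t),(y,s)\in Q_{1/2}$. Moreover, the flux $|\nabla u|^{p-2}\nabla u$ is Lipschitz continuous with respect to $x$ in $Q_{1/2}$, with constant $C(n,p,M)$.
\end{Th}

Weak solutions are locally bounded for $p>2$. Hence, by Theorem A and Theorem \ref{T1}, all of their first derivatives are locally H\"older continuous.

\begin{Rem}
The travelling wave
\begin{equation}\label{wave}
u=\Big(\frac{p-2}{p-1}(x_1+t)_+\Big)^{\frac{p-1}{p-2}},\qquad u_t=\Big(\frac{p-2}{p-1}(x_1+t)_+\Big)^{\frac1{p-2}},
\end{equation}
shows that $\alpha\leq1/(p-2)$. In particular $u_t$ need not be Lipschitz when $p>3$. We do not determine the best $\alpha$, and we do not treat the singular range $1<p<2$. The statement about the flux is a by-product, which depends only on Theorems A--C and Schauder theory. The new assertion is (\ref{main}).
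\end{Rem}

The second part of the paper contains two applications. The scaling $R^{-p'}u(Rx,R^{p'}t)$ preserves both (\ref{E}) and the size of $u_t$, and it fixes the solution $nt+|x|^{p'}/p'$. Thus $|x|^{p'}+|t|$ is the critical growth for the time derivative. We obtain rigidity at this growth and slightly beyond it.

\begin{Th}\label{T2} {\bf (Liouville theorem).}
Let $p>2$. There is $\beta=\beta(n,p)>0$ such that every weak solution of (\ref{E}) in $\R^n\times(-\infty,0]$ satisfying
$$|u(x,t)|\leq M\big(1+|x|^{p'}+|t|\big)^{1+\beta}$$
for some $M$ has the form $u(x,t)=ct+v(x)$, where $c$ is a constant and $\Delta_pv=c$.
\end{Th}

\begin{Th}\label{T3} {\bf (Strong maximum principle).}
Let $p>2$, let $\Omega\subset\R^n$ be open and connected, and let $u$ be a weak solution of (\ref{E}) in $\Omega\times(0,T]$. If $u_t$ attains its maximum or its minimum over $\Omega\times(0,T]$ at a point $(x_0,T)$, and $u_t(x_0,T)\neq0$, then $u_t$ is constant in $\Omega\times(0,T]$.
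\end{Th}

\begin{Rem}
Nothing is assumed about the critical points of $u$ in Theorem \ref{T3}. The wave (\ref{wave}) shows that the level zero must be excluded there. It also shows that Theorem \ref{T2} fails for large $\beta$.
\end{Rem}

Section 2 is devoted to Theorem \ref{T1}. The starting point is that $|\nabla u|^{2-p}$ is integrable on the set where $|u_t|$ is bounded below. For the elliptic equation $-\Delta_pu=f(u)>0$, integrability of the inverse weight was discovered by Damascelli and Sciunzi \cite{DS1,DS2}, who derived from it a Harnack inequality for the linearized operator. In our case the right-hand side is the unknown $u_t$ itself, which has no sign and no known regularity. We therefore cut off in the values of $u_t$, and control the resulting error by the energy of $u_t$. With Theorem C this yields a Poincar\'e inequality on balls of every size (Lemma \ref{L4}). We then use De Giorgi's iteration, Moser's logarithmic test function \cite{M} and DiBenedetto's intrinsic cylinders \cite{D2}. Theorems \ref{T2} and \ref{T3} are proved in Section 3. The appendix records an elementary weighted inequality.

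Throughout, a weak solution in $\Omega\times(t_1,t_2]$ is a distributional solution that belongs to $C([t,t_2];L^2(\Omega'))\cap L^p(t,t_2;W^{1,p}(\Omega'))$ for all $\Omega'\Subset\Omega$ and $t>t_1$. We write $f_B$ for the mean of $f$ over a ball $B$, and $2B$ for the concentric ball of twice the radius. The letters $C$ and $c$ denote positive constants that depend only on $n$, $p$ and the parameters named in the statement being proved.

\section{H\"older estimates for the time derivative}

We prove a priori estimates for the regularized equation
\begin{equation}\label{Eeps}
u_t=\dv\big(q^{p-2}\nabla u\big),\qquad q=\big(|\nabla u|^2+\varepsilon^2\big)^{1/2},
\end{equation}
and let $\varepsilon\to0$ at the end. A {\it regular solution} is a smooth solution of (\ref{Eeps}) for some $\varepsilon>0$. No constant will depend on $\varepsilon$.

Note that $u+\varepsilon x_{n+1}$ solves (\ref{E}) in $n+1$ space variables. Hence Theorem A holds for (\ref{Eeps}), uniformly for $\varepsilon\leq1$. For the same reason, the elliptic estimate of DiBenedetto \cite{D1} and Tolksdorf \cite{T} holds in the following form: if $v=v(x)$ satisfies $q\leq1$ and $|\dv(q^{p-2}\nabla v)|\leq1$ in $B_1$, where $q=(|\nabla v|^2+\varepsilon^2)^{1/2}$, then
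\begin{equation}\label{ell}
\|\nabla v\|_{C^{\gamma}(B_s)}\leq C(n,p,s)\quad\text{for all }s<1,\qquad\gamma=\gamma(n,p)>0.
\end{equation}

For a regular solution set
$$w=u_t,\qquad\rho=q^{p-2},\qquad A=\rho\Big(I+(p-2)\frac{\nabla u\otimes\nabla u}{q^2}\Big),\qquad H=D^2u,$$
and $\LL f=\dv(A\nabla f)-f_t$. Then $\rho I\leq A\leq(p-1)\rho I$. Differentiating (\ref{Eeps}) gives
$$\LL w=0,\qquad\LL u_k=0\quad(u_k=\partial u/\partial x_k).$$
Since $w=\tr(AH)$, the Cauchy--Schwarz inequality for matrices gives
\begin{equation}\label{key}
w^2\leq\tr A\cdot\tr(HAH)\leq(n+p-2)\,\rho\,S,\qquad S:=\tr(HAH)=\sum_kA\nabla u_k\cdot\nabla u_k.
\end{equation}
Finally, for $r,\mu>0$ the function
\begin{equation}\label{scale}
\tilde u(x,t)=\frac{u(x_0+rx,\,t_0+r^2\mu^{2-p}t)}{r\mu}
\end{equation}
is a regular solution with parameter $\varepsilon/\mu$. At corresponding points, $\tilde q=q/\mu$ and $\tilde w=r\mu^{1-p}w$.

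We begin with the form of Theorem B that we need, and include a short Bernstein argument in the spirit of \cite{LLYZ}.

\begin{Lemma}\label{L1}
If $u$ is a regular solution in $Q_1$ with $q\leq1$, then $|w|\leq C$ in $Q_{1/2}$.
\end{Lemma}

\begin{proof}[\bf Proof of Lemma \ref{L1}]
Let $\zeta$ be smooth, with $0\leq\zeta\leq1$, $\zeta=1$ in $Q_{1/2}$ and $\zeta=0$ on the parabolic boundary of $Q_{3/4}$. Put $m=\sup_{Q_{3/4}}\zeta|w|$. We have $|\dv A|\leq Cq^{p-3}|H|$, $|w|\leq Cq^{p-2}|H|$ and $q\leq1$. Therefore
\begin{align*}
\LL(\zeta^2w^2)&=2\zeta^2A\nabla w\cdot\nabla w+8\zeta wA\nabla\zeta\cdot\nabla w+w^2\LL(\zeta^2)\\
&\geq w^2\big(\LL(\zeta^2)-8A\nabla\zeta\cdot\nabla\zeta\big)\\
&\geq-Cw^2\big(1+\zeta q^{p-3}|H|\big)\geq-C(1+m)q^{2p-5}|H|^2.
\end{align*}
The Hessian of $q^{p-1}$, as a function of $\nabla u$, is at least $(p-1)\min\{1,p-2\}q^{p-3}I$. Since $\LL u_k=0$, it follows that $\LL(q^{p-1})\geq cq^{2p-5}|H|^2$. So $\zeta^2w^2+C(1+m)q^{p-1}$ is a subsolution of $\LL$ for a suitable $C$. The maximum principle gives $m^2\leq C(1+m)$.
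\end{proof}

From here until Proposition \ref{P2}, $u$ is a regular solution in $Q_1$ with
\begin{equation}\label{norm}
q\leq1\quad\text{and}\quad|w|\leq1\quad\text{in }Q_1.
\end{equation}
Theorem C is used only in the next lemma. The argument is the compactness method of \cite{ATU}.

\begin{Lemma}\label{L2}
There are $\theta\in(0,1/8]$, $\delta\in(0,1)$ and $C$, depending only on $n$ and $p$, such that the following hold.

(a) $q(y,t)\leq C\big(q(x,t)+|x-y|^{1/(p-1)}\big)$ for $x,y\in B_{1/2}$ and $t\in(-1,0]$.

(b) If $|w|\leq\delta$ in $Q_1$ and $q(0,0)\leq\delta$, then $q^{p-1}\leq\theta/2$ in $B_\theta\times(-1,0]$.
\end{Lemma}

\begin{proof}[\bf Proof of Lemma \ref{L2}]
Since $\alpha_0(p-1)>1$, we can fix $\theta\leq1/8$ with $(C_0\theta^{\alpha_0})^{p-1}\leq\theta/4$. We claim that there is $\delta_0\in(0,1)$ such that, for smooth $v=v(x)$ and $q=(|\nabla v|^2+\varepsilon^2)^{1/2}$,
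\begin{equation}\label{claim}
\left.\begin{array}{c}q\leq1,\ \ |\dv(q^{p-2}\nabla v)|\leq\delta_0\ \text{ in }B_1,\\ q(0)\leq\delta_0\end{array}\right\}\ \Longrightarrow\ q^{p-1}\leq\frac\theta2\ \text{ in }B_\theta.
\end{equation}
Otherwise there are counterexamples $v_i$ for $\delta_0=1/i$, with $v_i(0)=0$. Their parameters satisfy $\varepsilon_i\leq q_i(0)\to0$. By (\ref{ell}), a subsequence converges in $C^1_{loc}(B_1)$ to a $p$-harmonic function $h$ with $|h|\leq1$ and $\nabla h(0)=0$. Theorem C gives $|\nabla h|^{p-1}\leq\theta/4$ in $B_\theta$. As $q_i\to|\nabla h|$ uniformly in $B_\theta$, this is a contradiction.

(a) Fix $t$ and $x\in B_{1/2}$. Put $r_j=\theta^j\delta_0/2$ and $\mu_j=\theta^{j/(p-1)}$, so that $r_j\mu_j^{1-p}=\delta_0/2$. Suppose that $q\leq\mu_j$ in $B_{r_j}(x)$, which is true for $j=0$, and that $q(x)\leq\delta_0\mu_j$. Rescaling by (\ref{scale}) and using (\ref{claim}), we get $q\leq\mu_{j+1}$ in $B_{r_{j+1}}(x)$. The assertion is trivial if $|x-y|\geq r_0$. Otherwise let $j$ be the first index for which $q(x)>\delta_0\mu_j$ or $|x-y|\geq r_{j+1}$. Then $y\in B_{r_j}(x)$, and
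$$q(y)\leq\mu_j\leq\max\big\{q(x)/\delta_0,\ C|x-y|^{1/(p-1)}\big\}.$$

(b) The function $u(\cdot,t)-u(\cdot,0)$ is bounded by $\delta$. By (\ref{ell}), its gradient is bounded in $C^\gamma(B_{1/2})$. Using difference quotients with step $\sqrt\delta<1/2$, we find
$$q(0,t)\leq q(0,0)+|\nabla u(0,t)-\nabla u(0,0)|\leq\delta+2\sqrt\delta+C\delta^{\gamma/2}.$$
Choose $\delta$ so small that the right-hand side is at most $\delta_0$, and apply (\ref{claim}) at each time.
\end{proof}

Next we estimate the inverse of the weight, first in space-time and then on a time slice.

\begin{Lemma}\label{L3}
(a) $\displaystyle\iint_{Q_{1/2}}\frac{w^2}{\rho}\leq C$.

(b) Let $\ell>0$ and fix a time. Let $\xi$ be a Lipschitz function with compact support in $B_1$, such that $|w|\geq\ell$ wherever $\xi\neq0$. Then
$$\int\frac{\xi^2}\rho\leq C(n,p,\ell)\int q^p\big(|\nabla\xi|^2+\xi^2|\nabla w|^2\big).$$
\end{Lemma}

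\begin{proof}[\bf Proof of Lemma \ref{L3}]
Let $\xi$ be any Lipschitz function with compact support in $B_1$. Multiply $\dv(A\nabla u_k)=w_k$ by $u_k\xi^2$, sum over $k$ and integrate by parts. Since
$$2\Big|\xi\sum_ku_kA\nabla u_k\cdot\nabla\xi\Big|\leq\frac12\xi^2S+2q^2A\nabla\xi\cdot\nabla\xi,$$
we obtain, with (\ref{key}),
\begin{equation}\label{slice}
\frac1{n+p-2}\int\xi^2\frac{w^2}\rho\leq\int\xi^2S\leq4(p-1)\int q^p|\nabla\xi|^2-2\int\xi^2\nabla u\cdot\nabla w.
\end{equation}
For (a), take a cut-off function $\xi$ that is independent of time and equals $1$ on $B_{1/2}$. The last term is then $-\frac{d}{dt}\int\xi^2q^2$. Integrate in time and use $q\leq1$.

For (b), put $\kappa_0=\ell^2/(n+p-2)$. The left-hand side of (\ref{slice}) is at least $\kappa_0\int\xi^2/\rho$, while
$$2|\nabla u\cdot\nabla w|\leq\frac{\kappa_0}{2\rho}+\frac2{\kappa_0}q^p|\nabla w|^2.$$
The first term on the right is absorbed.
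\end{proof}

Given $\ell>0$, we call a function $\phi$ {\it $\ell$-admissible} if
$$\phi=\frac{w-k}d\ \text{ for constants }k\in\R,\ 0<|d|\leq1,\qquad\text{and}\qquad|w|\geq\ell\ \text{ on }\{0<\phi<1\}.$$
Such a function satisfies $\LL\phi=0$ and $|\nabla w|\leq|\nabla\phi|$. No condition is imposed on the set $\{\phi\geq1\}$, where $w$ may vanish and $\rho$ may be arbitrarily small. The following lemma takes the place of the Sobolev inequality.

\begin{Lemma}\label{L4}
Let $\phi$ be $\ell$-admissible, and fix a time. Put
$$f=\min\{(3\phi-1)_+,1\},\qquad g=\rho\,|\nabla\phi|^2\,{\bf1}_{\{0<\phi<1\}}.$$

(a) For every ball $B$ of radius $r$ with $2B\subset B_{1/2}$,
\begin{equation}\label{poinc}
\frac1{|B|}\int_B|f-f_B|\leq C(n,p,\ell)\Big(r^{p'-n}\int_{2B}g\Big)^{1/2}.
\end{equation}

(b) If $s,h>0$, $s+2h\leq1/2$ and $\int_{B_{s+2h}}\phi_+^2\leq|B_h|/18$, then
$$\big|\{\phi\geq1\}\cap B_s\big|\leq C(n,p,\ell)\,h^{p'}\int_{B_{s+2h}}g.$$
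\end{Lemma}

\begin{proof}[\bf Proof of Lemma \ref{L4}]
(a) Put $a=(p-2)/(p-1)$, so that $p'+a=2$. Put also
$$e=r^{p'-n}\int_{2B}g,\qquad\chi=\big(\min\{3\phi,\,1,\,3-3\phi\}\big)_+.$$
The function $\chi$ vanishes outside $\{0<\phi<1\}$ and equals $1$ on $\{1/3\leq\phi\leq2/3\}$. We claim that
\begin{equation}\label{inv}
\int_B\frac{\chi^2}\rho\leq Cr^{n-a}(1+e).
\end{equation}
If $q\geq r^{1/(p-1)}$ throughout $2B$, then $\rho\geq r^a$ there and (\ref{inv}) is clear. Otherwise Lemma \ref{L2}(a) gives $q\leq Cr^{1/(p-1)}$ throughout $2B$. Let $\zeta$ be a cut-off function supported in $2B$, with $\zeta=1$ on $B$ and $|\nabla\zeta|\leq2/r$. We apply Lemma \ref{L3}(b) to $\xi=\chi\zeta$. Since $q^p=q^2\rho$ and $\rho(|\nabla\chi|^2+\chi^2|\nabla w|^2)\leq10g$ almost everywhere,
$$\int_B\frac{\chi^2}\rho\leq Cr^{p'-2+n}+Cr^{2/(p-1)}\int_{2B}g=Cr^{n-a}(1+e).$$
This proves (\ref{inv}).

Almost everywhere, $|\nabla f|\leq3g^{1/2}\chi\rho^{-1/2}$. By the usual $L^1$ Poincar\'e inequality and (\ref{inv}),
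\begin{align*}
\frac1{|B|}\int_B|f-f_B|\leq Cr^{1-n}\int_B|\nabla f|&\leq Cr^{1-n}\big(r^{n-p'}e\big)^{1/2}\big(r^{n-a}(1+e)\big)^{1/2}\\
&=C\sqrt{e(1+e)}.
\end{align*}
This gives (\ref{poinc}) when $e\leq1$. When $e>1$, (\ref{poinc}) follows from $0\leq f\leq1$.

(b) We use the standard telescoping argument (see \cite{HK}). Let $G$ be the Hardy--Littlewood maximal function of $g{\bf1}_{B_{s+2h}}$. Let $x\in B_s$ satisfy $\phi(x)\geq1$. Then $f(x)=1$, while $f_{B_h(x)}\leq1/2$ because $f\leq9\phi_+^2$. Put $B^i=B_{2^{-i}h}(x)$. By the continuity of $f$ and (\ref{poinc}),
$$\frac12\leq\sum_{i\geq0}|f_{B^{i+1}}-f_{B^i}|\leq C\sum_{i\geq0}(2^{-i}h)^{p'/2}G(x)^{1/2}\leq C\big(h^{p'}G(x)\big)^{1/2}.$$
Thus $\{\phi\geq1\}\cap B_s\subset\{G\geq ch^{-p'}\}$. The weak type $(1,1)$ inequality finishes the proof.
\end{proof}

We can now run De Giorgi's iteration.

\begin{Lemma}\label{L5}
Let $\ell>0$, $K\geq1$ and $0<R\leq1/2$. There is $\nu_0=\nu_0(n,p,\ell,K,R)>0$ such that, if $\phi$ is $\ell$-admissible, $\phi\leq K$ in $Q_R$, and $|\{\phi>0\}\cap Q_R|\leq\nu_0$, then $\phi\leq1$ in $Q_{R/2}$.
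\end{Lemma}

\begin{proof}[\bf Proof of Lemma \ref{L5}]
For $j\geq0$ put
$$R_j=\frac R2(1+2^{-j}),\qquad R_j'=\frac{R_j+R_{j+1}}2,\qquad\phi_j=2^{j+1}(\phi-1+2^{-j}),$$
and $Y_j=|\{\phi_j>0\}\cap Q_{R_j}|$. Each $\phi_j$ is $\ell$-admissible, $\phi_j\leq2^{j+1}K$ in $Q_R$, and $\{\phi_{j+1}>0\}=\{\phi_j>1\}$.

Test $\LL\phi_j=0$ with $(\phi_j)_+\zeta^2$, where $\zeta$ is a cut-off function between $Q_{R_j'}$ and $Q_{R_j}$. Since $\rho\leq1$, we get
\begin{equation}\label{energy}
\sup_{-R_j'^2<t\leq0}\int_{B_{R_j'}}(\phi_j)_+^2+\iint_{Q_{R_j'}}\rho\,|\nabla(\phi_j)_+|^2\leq C_116^jY_j,
\end{equation}
with $C_1=C_1(n,p,K,R)$. We may assume $Y_j>0$. Define $h$ by $|B_h|/18=C_116^jY_j$.

Suppose first that $2h\leq R_j'-R_{j+1}=2^{-j-3}R$. Then Lemma \ref{L4}(b) applies to $\phi_j$, with $s=R_{j+1}$, at every time in $(-R_{j+1}^2,0]$. Integrating in time and using (\ref{energy}), we obtain
$$Y_{j+1}\leq Ch^{p'}16^jY_j.$$
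If instead $2h>2^{-j-3}R$, the same inequality follows from $Y_{j+1}\leq Y_j$. In both cases
$$Y_{j+1}\leq C\big(16^jY_j\big)^{1+p'/n}.$$
Hence $Y_j\to0$ if $Y_0$ is small enough.
\end{proof}

\begin{Lemma}\label{L6}
Let $\ell,\nu>0$. There are $\eta,r_1\in(0,1)$, depending only on $n,p,\ell,\nu$, such that, if $v\geq0$ is $\ell$-admissible and $|\{v\geq1/2\}\cap Q_{1/4}|\geq\nu$, then $v\geq\eta$ in $Q_{r_1}$.
\end{Lemma}

\begin{proof}[\bf Proof of Lemma \ref{L6}]
Put $R^2=\nu/(2|B_{1/4}|)\leq1/32$. There is a time $t_1\in(-1/16,-R^2]$ with $|\{v(\cdot,t_1)\geq1/2\}\cap B_{1/4}|\geq\nu$. Fix a radially nonincreasing cut-off function $\zeta=\zeta(x)$, supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$, and put $Z=\int\zeta^2$. For a small $\tau>0$ let
$$\psi=\Psi(v),\qquad\Psi(s)=\log^+\frac1{2(s+\tau)},\qquad\Lambda=\log\frac1{2\tau}\geq1.$$
Then $0\leq\psi\leq\Lambda$, and $\psi=0$ where $v\geq1/2$.

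We have $\Psi''\geq(\Psi')^2$ in the sense of distributions, and this inequality is preserved by mollification. Hence $\LL\psi\geq A\nabla\psi\cdot\nabla\psi$ weakly. Testing with $\zeta^2$, we get for $t_1\leq t\leq0$
\begin{equation}\label{log}
\int\psi(\cdot,t)\zeta^2+\frac12\int_{t_1}^t\!\int\rho\,|\nabla\psi|^2\zeta^2\leq\int\psi(\cdot,t_1)\zeta^2+C\leq\Lambda(Z-\nu)+C.
\end{equation}
So the mean $\bar\psi(t)=Z^{-1}\int\psi(\cdot,t)\zeta^2$ is at most $\Lambda-\Lambda\nu/Z+C$. On $\{v<\tau\}$ we have $\psi\geq\Lambda-\log2$. If $\Lambda$ is large, it follows that $\psi-\bar\psi\geq\Lambda\nu/(2Z)$ on $\{v<\tau\}\cap Q_R$.

Almost everywhere on $\{\nabla\psi\neq0\}$ we have $0<v<1$, and thus $|w|\geq\ell$. By Lemma \ref{LA} of the appendix, (\ref{log}) and Lemma \ref{L3}(a),
\begin{align*}
\frac{\Lambda\nu}{2Z}\big|\{v<\tau\}\cap Q_R\big|&\leq\int_{t_1}^0\!\int|\psi-\bar\psi|\zeta^2\leq C\int_{t_1}^0\!\int|\nabla\psi|\zeta^2\\
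&\leq C\Big(\int_{t_1}^0\!\int\rho\,|\nabla\psi|^2\zeta^2\Big)^{1/2}\Big(\iint_{Q_{1/2}}\frac{w^2}{\ell^2\rho}\Big)^{1/2}\leq C\sqrt\Lambda.
\end{align*}
Fix $\tau$ so small that $|\{v<\tau\}\cap Q_R|\leq\nu_0(n,p,\ell,2,R)$. The function $\phi=2(\tau-v)/\tau$ is $\ell$-admissible and at most $2$. Lemma \ref{L5} gives $v\geq\tau/2$ in $Q_{R/2}$.
\end{proof}

The last two lemmas reduce the oscillation of $w$ whenever $w$ is not uniformly small.

\begin{Prop}\label{P1}
Let $0<\ell\leq1/2$. There are $\kappa\in(1/2,1)$ and $r_*\in(0,1)$, depending only on $n,p,\ell$, such that
$$\sup_{Q_1}|w|\geq2\ell\quad\Longrightarrow\quad\osc_{Q_{r_*}}w\leq\kappa\osc_{Q_1}w.$$
\end{Prop}

\begin{proof}[\bf Proof of Proposition \ref{P1}]
Replacing $u$ by $-u$ if necessary, we may assume $m=\sup_{Q_1}w\geq2\ell$. We may also assume $\omega=\osc_{Q_1}w>0$. Put $d=\ell\omega/2\leq\ell$ and $v=(m-w)/d$. Then $0\leq v\leq2/\ell$, and $w\geq\ell$ on $\{v\leq1\}$. So both $v$ and $2v-1$ are $\ell$-admissible. Let $\nu=\nu_0(n,p,\ell,4/\ell,1/4)$.

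If $|\{v>1/2\}\cap Q_{1/4}|\leq\nu$, then Lemma \ref{L5}, applied to $2v-1$, gives $v\leq1$ in $Q_{1/8}$. Hence $\osc_{Q_{1/8}}w\leq d\leq\omega/4$. Otherwise Lemma \ref{L6} gives $v\geq\eta$ in $Q_{r_1}$, and $\osc_{Q_{r_1}}w\leq(1-\eta\ell/2)\omega$.
\end{proof}

When $w$ is uniformly small, Lemma \ref{L2}(b) allows us to lower the unit in which $w$ is measured. We now alternate the two mechanisms.

\begin{Prop}\label{P2}
Let $\delta$ be as in Lemma \ref{L2}. There is $\alpha=\alpha(n,p)\in(0,1)$ such that every regular solution in $Q_1$ with $q\leq1$ and $|w|\leq\delta$ satisfies
$$\osc_{Q_r}w\leq Cr^\alpha\quad(0<r\leq1),\qquad\big(\rho\,|D^2u|\big)(0,0)\leq C.$$
\end{Prop}

\begin{proof}[\bf Proof of Proposition \ref{P2}]
We shall choose numbers $1=\lambda_0\geq\lambda_1\geq\cdots>0$. Given $\lambda_j$, put
$$r_j=\theta^j,\qquad\mu_j=(\lambda_jr_j)^{1/(p-1)},\qquad P_j=B_{r_j}\times(-r_j^2\mu_j^{2-p},0].$$
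Let $u^{(j)}$ be the rescaling (\ref{scale}) about the origin with $(r,\mu)=(r_j,\mu_j)$. It transforms $P_j$ into $Q_1$, $q$ into $q/\mu_j$, and $w$ into $w/\lambda_j$. We maintain the property
\begin{equation}\label{ind}
q\leq\mu_j\quad\text{and}\quad|w|\leq\delta\lambda_j\quad\text{in }P_j,
\end{equation}
which holds for $j=0$.

Assume (\ref{ind}). If $q(0,0)>\delta\mu_j$, we stop and set $J=j$. Otherwise we define
$$\lambda_{j+1}=\begin{cases}\lambda_j/2&\text{if }\sup_{P_j}|w|\leq\delta\lambda_j/2,\\ \lambda_j&\text{if }\sup_{P_j}|w|>\delta\lambda_j/2.\end{cases}$$
The ratio of the heights of $P_{j+1}$ and $P_j$ is at most $\theta^2(2/\theta)^{(p-2)/(p-1)}\leq2\theta\leq1/4$. In particular $P_{j+1}\subset P_j$, and the bound on $w$ in (\ref{ind}) holds for $j+1$. Lemma \ref{L2}(b), applied to $u^{(j)}$, gives
$$q^{p-1}\leq\frac\theta2\mu_j^{p-1}\leq\mu_{j+1}^{p-1}\quad\text{in }P_{j+1}.$$
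So (\ref{ind}) holds for $j+1$. The process stops, because $q\geq\varepsilon$ and $\mu_j\to0$.

Let $\omega_j=\osc_{P_j}w$. Take $\kappa$ and $r_*$ from Proposition \ref{P1} with $\ell=\delta/4$, and fix an integer $N$ with $2^{-N}\leq r_*$. Suppose that $j+N\leq J$. In the variables of $u^{(j)}$, the cylinder $P_{j+N}$ lies in $Q_{2^{-N}}$. Either $\lambda_{j+1}=\lambda_j/2$, or Proposition \ref{P1} applies to $u^{(j)}$ and gives $\omega_{j+N}\leq\kappa\omega_j$. Both sequences are nonincreasing, so in either case
$$\lambda_{j+N}\,\omega_{j+N}\leq\kappa\,\lambda_j\,\omega_j.$$
Moreover $\omega_j\leq2\lambda_j$ by (\ref{ind}). Hence $\omega_j^2\leq2\lambda_j\omega_j\leq4\kappa^{\lfloor j/N\rfloor}$, that is,
\begin{equation}\label{decay}
\omega_j\leq Cr_j^{\alpha_1}\quad\text{for }0\leq j\leq J,\qquad\alpha_1=\alpha_1(n,p)>0.
\end{equation}
Since $\mu_j\leq1$, we have $Q_{r_j}\subset P_j$. This proves the oscillation estimate for $r\geq r_J$.

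It remains to consider $\tilde u=u^{(J)}$. It satisfies $|\tilde u-\tilde u(0,0)|\leq2$ and $\tilde q\leq1$ in $Q_1$, and $\tilde q(0,0)>\delta$. By Theorem A, $\tilde q\geq\delta/2$ in $Q_c$ for some $c=c(n,p)$. There the matrix $\tilde A$ is uniformly elliptic and uniformly H\"older continuous. Apply the De Giorgi--Nash--Moser estimate to $\tilde w$, and the Schauder estimate to $\tilde u_t=\tr(\tilde AD^2\tilde u)$ (see \cite{LSU}). We obtain $\alpha_2=\alpha_2(n,p)\in(0,1)$ with
$$\osc_{Q_s}\tilde w\leq Cs^{\alpha_2}\osc_{Q_1}\tilde w\quad(0<s\leq1),\qquad|D^2\tilde u(0,0)|\leq C.$$
For $r\leq r_J$, the cylinder $Q_r$ corresponds to a subset of $Q_{r/r_J}$. By (\ref{decay}),
$$\osc_{Q_r}w\leq C(r/r_J)^{\alpha_2}r_J^{\alpha_1}\leq Cr^\alpha,\qquad\alpha=\min\{\alpha_1,\alpha_2\}.$$
Finally, $(\rho\,|D^2u|)(0,0)\leq C\mu_J^{p-1}/r_J=C\lambda_J\leq C$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
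For $0<\varepsilon\leq1$ let $u^\varepsilon$ be the weak solution of (\ref{Eeps}) in $Q_{7/8}$ that agrees with $u$ on the parabolic boundary. It exists by the theory of monotone operators, and $|u^\varepsilon|\leq M$ by the maximum principle. Write $a_\varepsilon(z)=(|z|^2+\varepsilon^2)^{(p-2)/2}z$. Testing the difference of the two equations with $u^\varepsilon-u$ gives
$$\iint_{Q_{7/8}}|\nabla u^\varepsilon-\nabla u|^p\leq C\iint_{Q_{7/8}}|a_\varepsilon(\nabla u)-a_0(\nabla u)|^{p'}\longrightarrow0.$$
By Theorem A, $\nabla u^\varepsilon$ is locally bounded and H\"older continuous, uniformly in $\varepsilon$. For fixed $\varepsilon$, linear theory \cite{LSU} then shows that $u^\varepsilon$ is smooth. So $u^\varepsilon$ is a regular solution, and $q\leq\mu$ in $Q_{3/4}$ for some $\mu=\mu(n,p,M)\geq1$.

Let $z_0\in Q_{1/2}$. Rescale $u^\varepsilon$ about $z_0$ by (\ref{scale}), with this $\mu$ and $r=1/4$. The result has $q\leq1$ in $Q_1$. By Lemma \ref{L1} it has $|w|\leq C_2$ in $Q_{1/2}$, where we may take $C_2\geq2$. A second rescaling, with $\mu=1$ and $r=\delta/C_2$, brings us to the situation of Proposition \ref{P2}. In the original variables we conclude that
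$$|u^\varepsilon_t(z_0)|+\big|\nabla\big(a_\varepsilon(\nabla u^\varepsilon)\big)(z_0)\big|\leq C,\qquad\osc_{z_0+Q_r}u_t^\varepsilon\leq Cr^\alpha\quad(0<r\leq c),$$
with $C$ and $c$ depending only on $n,p,M$. Taking for $z_0$ the later of two given points, we see that $u^\varepsilon$ satisfies (\ref{main}). By the Arzel\`a--Ascoli theorem, $u^\varepsilon$, $\nabla u^\varepsilon$ and $u^\varepsilon_t$ converge uniformly in $Q_{1/2}$ to $u$, $\nabla u$ and $u_t$. Both assertions pass to the limit.
\end{proof}

\section{Liouville Theorem and Strong Maximum Principle}

The first application follows from (\ref{main}) by scaling. The second follows from Lemma \ref{L6}, together with the uniform convergence of $u_t^\varepsilon$ just obtained.

\subsection{Ancient solutions}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
Let $\beta=\alpha/(8p)$. For $R\geq1$ put
$$L=R^{p'(1+\beta)},\qquad T=R^pL^{2-p}=R^{p'(1-(p-2)\beta)},\qquad u_R(x,t)=\frac{u(Rx,Tt)}L.$$
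Then $u_R$ solves (\ref{E}), $L/T=R^{p\beta}$, and $R^{1/2}\leq T\leq R^{p'}$. The growth assumption gives $|u_R|\leq9M$ in $Q_1$. Fix $(x,t)$ with $t\leq0$. For large $R$, Theorem \ref{T1} applied to $u_R$ yields
$$|u_t(x,t)-u_t(0,0)|\leq C\,\frac LT\Big(\frac{|x|}R+\frac{|t|^{1/2}}{T^{1/2}}\Big)^\alpha\leq C\big(|x|+|t|^{1/2}\big)^\alpha R^{p\beta-\alpha/4}.$$
The exponent of $R$ is $-\alpha/8$. Hence $u_t$ is a constant $c$, so that $u=ct+v(x)$ and $\Delta_pv=c$.
\end{proof}

\subsection{Extrema of the time derivative}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
Since $-u$ is also a solution, it is enough to treat a maximum $m=u_t(x_0,T)\neq0$. We claim that if $u_t(z_0)=m$, then $u_t=m$ in $z_0+Q_c$, where $c>0$ can be chosen uniformly for $z_0$ in a compact subset of $\Omega\times(0,T]$. As $\Omega$ is connected, every point of $\Omega\times(0,T]$ can be reached from $(x_0,T)$ by a finite chain of such cylinders. So the claim implies the theorem.

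Approximate $u$ near $z_0$ and rescale, as in the proof of Theorem \ref{T1}. The scaling factors depend only on the compact set and on a local bound for $u$. Keeping the same letters for the rescaled objects, we have $z_0=(0,0)$, the functions $u^\varepsilon$ satisfy (\ref{norm}), and $u^\varepsilon_t\to u_t$ uniformly in $Q_1$. In particular $m_\varepsilon=\sup_{Q_1}u^\varepsilon_t\to m$.

Suppose that $u_t\not\equiv m$ in $Q_{1/4}$. By continuity there are $d\in(0,|m|/4]$ and $\nu>0$ with $|\{u_t\leq m-d\}\cap Q_{1/4}|\geq\nu$. For small $\varepsilon$, the function
$$v^\varepsilon=\frac{m_\varepsilon-u_t^\varepsilon}d\geq0$$
is $(|m|/2)$-admissible, and $|\{v^\varepsilon\geq1/2\}\cap Q_{1/4}|\geq\nu$. Lemma \ref{L6} gives $v^\varepsilon(0,0)\geq\eta$, with $\eta>0$ independent of $\varepsilon$. But $v^\varepsilon(0,0)\to0$. This contradiction proves the claim.
\end{proof}

\section*{Appendix A}

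The proof of Lemma \ref{L6} used the following $L^1$ form of Moser's weighted Poincar\'e inequality \cite{M}.

\begin{lemma}\label{LA}
Let $\zeta$ be continuous, radially nonincreasing and supported in $B_1$, with $0\leq\zeta\leq1$ and $Z=\int\zeta^2>0$. For a Lipschitz function $\psi$ put $\bar\psi=Z^{-1}\int\psi\zeta^2$. Then
$$\int|\psi-\bar\psi|\,\zeta^2\leq\frac{C(n)}Z\int|\nabla\psi|\,\zeta^2.$$
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{LA}]
For $0<s<1$ the set $D_s=\{\zeta^2>s\}$ is empty or a ball of radius at most $1$, and
$$\zeta^2(x)\zeta^2(y)\leq\min\{\zeta^2(x),\zeta^2(y)\}=\int_0^1{\bf1}_{D_s}(x){\bf1}_{D_s}(y)\,ds.$$
By the Poincar\'e inequality on each $D_s$,
\begin{align*}
Z\int|\psi-\bar\psi|\,\zeta^2&\leq\int_0^1\int_{D_s}\int_{D_s}|\psi(x)-\psi(y)|\,dx\,dy\,ds\\
&\leq C\int_0^1\int_{D_s}|\nabla\psi|\,dx\,ds=C\int|\nabla\psi|\,\zeta^2.\qedhere
\end{align*}
\end{proof}

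\begin{thebibliography}{99}

\bibitem{ATU} D.J. Ara\'ujo, E.V. Teixeira, J.M. Urbano, A proof of the $C^{p'}$-regularity conjecture in the plane, Adv. Math. 316 (2017) 541--553.

\bibitem{BK} A. Baernstein II, L.V. Kovalev, On H\"older regularity for elliptic equations of non-divergence type in the plane, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005) 295--317.

\bibitem{CM} A. Cianchi, V.G. Maz'ya, Second-order regularity for parabolic $p$-Laplace problems, J. Geom. Anal. 30 (2020) 1565--1583.

\bibitem{DS1} L. Damascelli, B. Sciunzi, Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations, J. Differential Equations 206 (2004) 483--515.

\bibitem{DS2} L. Damascelli, B. Sciunzi, Harnack inequalities, maximum and comparison principles, and regularity of positive solutions of $m$-Laplace equations, Calc. Var. Partial Differential Equations 25 (2006) 139--159.

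\bibitem{D1} E. DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, Nonlinear Anal. 7 (1983) 827--850.

\bibitem{D2} E. DiBenedetto, Degenerate Parabolic Equations, Springer, New York, 1993.

\bibitem{DF} E. DiBenedetto, A. Friedman, H\"older estimates for nonlinear degenerate parabolic systems, J. Reine Angew. Math. 357 (1985) 1--22.

\bibitem{FPS} Y. Feng, M. Parviainen, S. Sarsa, On the second-order regularity of solutions to the parabolic $p$-Laplace equation, J. Evol. Equ. 22 (2022).

\bibitem{HK} P. Haj\l asz, P. Koskela, Sobolev met Poincar\'e, Mem. Amer. Math. Soc. 145 (2000), no. 688.

\bibitem{LSU} O.A. Ladyzhenskaya, V.A. Solonnikov, N.N. Ural'tseva, Linear and Quasi-linear Equations of Parabolic Type, Amer. Math. Soc., Providence, 1968.

\bibitem{LLYZ} S.-C. Lee, Y. Lian, H. Yun, K. Zhang, Time derivative estimates for parabolic $p$-Laplace equations and applications to optimal regularity, arXiv preprint, 2025.

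\bibitem{LO} Lee, Oh, Proof of the $C^{p'}$-regularity conjecture, arXiv:2612.21067.

\bibitem{LY} S.-C. Lee, H. Yun, Time derivative estimates for normalized parabolic $p$-Laplace equations, arXiv:2609.15501.

\bibitem{L} P. Lindqvist, On the time derivative in a quasilinear equation, Skr. K. Nor. Vidensk. Selsk. (2008), no. 2, 1--7.

\bibitem{M} J. Moser, A Harnack inequality for parabolic differential equations, Comm. Pure Appl. Math. 17 (1964) 101--134.

\bibitem{T} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, J. Differential Equations 51 (1984) 126--150.

\bibitem{P1} Sharp gradient estimates for the $p$-Poisson equation in dimensions three and four, preprint, arXiv:2612.41220.

\bibitem{P2} Time derivative estimates for degenerate and singular parabolic equations, preprint, arXiv:2612.47013.

\end{thebibliography}

\end{document}
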